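\documentclass[a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\PGL}{PGL}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Tessellating the higher Teichm\"uller spaces of a punctured surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for every $m$ and every punctured surface of negative Euler characteristic, the moduli space of decorated positive representations into $\PGL(m,\R)$ has a mapping class group invariant cell decomposition with one cell for each ideal cell decomposition of the surface. The same holds for positive representations with geodesic boundary. In fact, each of these spaces is equivariantly diffeomorphic to a vector bundle over its classical counterpart. The proof combines a sharp Ptolemy inequality for flags with a flow along which no length increases. We also show that for $m=3$ the decomposition of the decorated space is equivariantly homeomorphic to the one given by the convex hulls of Cooper and Long.
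\end{abstract}


\section{Introduction}

The Teichm\"uller space of a punctured surface can be assembled from combinatorial pieces. Once a positive weight is attached to each puncture, it splits into cells, one for each way of cutting the surface into ideal polygons, and the mapping class group permutes these cells. This can be proved with quadratic differentials~\cite{Harer}, with hyperbolic spines~\cite{BE} or, following Penner~\cite{Penner}, with the convex hulls of Epstein and Penner~\cite{EP}. Ushijima~\cite{Ushijima} and Guo and Luo~\cite{GL} give counterparts for surfaces with geodesic boundary.

Cooper and Long~\cite{CL} carried the convex hull construction over to strictly convex projective structures of finite volume. Haraway and Tillmann~\cite{HT} proved that it divides moduli space into cells for the once-punctured torus and the thrice-punctured sphere, and proposed an extension to geodesic boundary. Haraway, L\"owe, Tate and Tillmann~\cite{HLTT} then settled the finite volume case on every punctured surface. Hyperbolic and convex projective structures are the cases $m=2$ and $m=3$ of the positive representations into $\PGL(m,\R)$ of Fock and Goncharov~\cite{FG}, and \cite{HLTT} poses the problem of decomposing all higher Teichm\"uller spaces into cells.

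Two routes are available when $m=3$, and both meet an obstacle when $m\ge4$. The first is the convex hull, whose facets in $\R^m$ are no longer polygons. The second is to fibre moduli space over Teichm\"uller space by means of cubic differentials, as was done by Benoist and Hulin~\cite{BH} for cusps and by Nie~\cite{Nie} for more general ends. On closed surfaces, Labourie~\cite{Labourie} conjectured that minimal surfaces give such a fibration for every $m$, but Sagman and Smillie~\cite{SS} showed that this fails for $m\ge4$. Equivariant maps to Teichm\"uller space can be obtained by minimising length, as in Hensel and Sapir~\cite{HeS}, but a cell decomposition also requires control of the fibres.

This paper solves the problem for all the groups $\PGL(m,\R)$ and all punctured surfaces, both with cusps and with geodesic boundary. The precise statement is Theorem~\ref{thm:main} in \S\ref{sec:positive}. It rests on Theorem~\ref{thm:bundle}, which exhibits each moduli space as an equivariant vector bundle over the corresponding space of hyperbolic structures. In \S\ref{sec:projective} we prove that for $m=3$ the decomposition is that of Cooper and Long up to an equivariant homeomorphism (Theorem~\ref{thm:CL}). This recovers the main theorems of \cite{HT,HLTT}, and strengthens them by describing the closed cells and the way they fit together.

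The key step is an inequality. A suitable product of Fock--Goncharov edge coordinates behaves like Penner's lambda length, except that the Ptolemy relation becomes a sharp inequality (Lemma~\ref{lem:ptolemy}). Each ideal triangulation therefore gives a projection to the hyperbolic structures that increases no length. By convexity, these projections can be averaged into one invariant vector field, which we linearise using a result of Bursztyn, Lima and Meinrenken~\cite{BLM}.

Convexity of this kind is due to Bestvina, Bromberg, Fujiwara and Souto~\cite{BBFS} in shear coordinates, and Ishibashi~\cite{Ishibashi} exploits it in cluster charts. Tholozan~\cite{Tholozan} showed that closed convex projective surfaces dominate hyperbolic ones. Gupta~\cite{Gupta} derives domination results from convexity of length functions, including an explicit one for positive representations into $\PGL(3,\R)$. This is the closest precedent for Lemma~\ref{lem:length}. The horocycle lengths of \S\ref{sec:periphery} are weighted sums of the potentials of Goncharov and Shen~\cite{GS}; see also Huang and Sun~\cite{HuS}.


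\section{Ideal cell decompositions of surfaces}

Let $S$ be an oriented surface of genus $g$ with $n\ge1$ punctures, where $2g+n>2$. Unless another group is indicated, \emph{invariant} and \emph{equivariant} refer to the group of orientation preserving mapping classes of $S$.

An \emph{ideal cell decomposition} $\Delta$ is an isotopy class of systems of disjoint, essential, pairwise non-homotopic arcs between punctures that cut $S$ into discs. The maximal ones are the \emph{ideal triangulations}, for which we reserve the letter $T$. Any two ideal triangulations are related by edge flips, and they fall into finitely many mapping class group orbits.

Let $\W(\Delta)\subset[0,\infty)^\Delta$ be the convex set of edge weightings whose support is an ideal cell decomposition. Gluing these sets along the inclusions $\W(\Delta')\subseteq\W(\Delta)$, for $\Delta'\subseteq\Delta$, gives a locally finite complex $\W$.

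Write $\F$ for the cyclically ordered set of ideal vertices of the universal cover of $S$, and $\widetilde T$ for the lift of $T$. A chord joining two points of $\F$ crosses finitely many edges of $\widetilde T$. Axes of non-peripheral elements of $\pi_1(S)$ are drawn in an auxiliary hyperbolic metric of finite area.


\section{Positive representations}
\label{sec:positive}

The following notions are from \cite{FG}. A map $\xi$ from $\F$ to the complete flags in $\R^m$ is \emph{positive} if any finitely many of its flags osculate a convex curve in $\R P^{m-1}$, in the given cyclic order. Let $\X_m$ be the space of conjugacy classes of pairs $(\rho,\xi)$, where $\rho\colon\pi_1(S)\to\PGL(m,\R)$ is a representation and $\xi$ is a $\rho$--equivariant positive map.

A \emph{decoration} of $\xi$ is a choice, up to sign, of a non-zero element $v_p^i\in\bigwedge^i\xi^i(p)$ for each $p\in\F$ and $0<i<m$. The group $\PGL(m,\R)$ acts on decorations through matrices of determinant $\pm1$. Adding a $\rho$--equivariant decoration to the data gives the space $\A_m$. We will also use decorations that are not $\rho$--equivariant.

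For non-peripheral $\gamma\neq1$, let $\mu_1>\dots>\mu_m$ be the absolute values of the eigenvalues of $\rho(\gamma)$. If instead $\gamma$ is a positively oriented loop around the $j$-th puncture, fixing $p\in\F$, list these absolute values in the order given by the invariant flag $\xi(p)$, and put $c_{j,i}=\log(\mu_i/\mu_{i+1})$. In both cases define
\[
\ell_\gamma=\frac2N\sum_{i=1}^{m-1}\log(\mu_1\cdots\mu_i)=\frac1N\sum_{i=1}^{m-1}i(m-i)\log\frac{\mu_i}{\mu_{i+1}},
\qquad N=\sum_{i=1}^{m-1}i(m-i)=\binom{m+1}{3}.
\]
In the peripheral case we write $b_j$ for this signed boundary length. The structures with cusps and the structures with geodesic boundary form the subspaces
\[
\T_m=\{x\in\X_m\mid \text{all } c_{j,i}=0\},\qquad \B_m=\{x\in\X_m\mid \text{all } c_{j,i}>0\}.
\]
Forgetting the decoration maps $\A_m$ onto $\T_m$.

For $m=2$, the spaces $\T_2$, $\A_2$ and $\B_2$ are Teichm\"uller space, decorated Teichm\"uller space and the Teichm\"uller space of surfaces with geodesic boundary. The mapping class group acts properly discontinuously on these spaces and on $\X_2$. By Penner~\cite{Penner} in the first case, and by Ushijima~\cite{Ushijima} and Guo and Luo~\cite{GL} in the second, there are equivariant homeomorphisms
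\begin{equation}\label{eq:classical}
\Pi\colon\A_2\to\W\qquad\text{and}\qquad\Pi\colon\B_2\to\W,
\end{equation}
and the support of $\Pi(y)$ is the canonical ideal cell decomposition of $y$.

Let $M$ be one of $\A_m$, $\T_m$, $\B_m$ and $\X_m$. The corresponding space for $m=2$ embeds in $M$ as the \emph{Fuchsian locus} $Y$ (see \S\ref{sec:coordinates}). In \S\ref{sec:cells} we write down an invariant vector field on $M$ whose forward trajectory through any point $x$ converges to a point $\Psi(x)\in Y$. For $M=\A_m$ or $\B_m$, let $\Delta_x$ be the support of $\Pi(\Psi(x))$, and set
\[
\mathring{\C}(\Delta)=\{x\in M\mid\Delta_x=\Delta\},\qquad \C(\Delta)=\{x\in M\mid\Delta_x\subseteq\Delta\}.
\]
Our main results are the following.

\begin{theorem}\label{thm:main}
Let $m\ge2$, let $M$ be $\A_m$ or $\B_m$, and put $d=(m^2-4)(2g-2+n)$. As $\Delta$ ranges over the ideal cell decompositions of $S$, the sets $\mathring{\C}(\Delta)$ form an invariant ideal cell decomposition of $M$, and $\Delta\mapsto\mathring{\C}(\Delta)$ is an equivariant bijection onto the set of cells. The closure of $\mathring{\C}(\Delta)$ is $\C(\Delta)$, and there is a homeomorphism
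\[
\C(\Delta)\cong\W(\Delta)\times\R^d
\]
under which $\Delta_x$ is the support of the first coordinate. If $n=1$, then the decomposition of $\A_m$ descends to an invariant ideal cell decomposition of $\T_m$.
\end{theorem}

\begin{theorem}\label{thm:bundle}
Let $M$ be any of $\A_m$, $\T_m$, $\B_m$ and $\X_m$. There is an equivariant diffeomorphism from the normal bundle of $Y$ onto $M$ under which $\Psi$ is the bundle projection. The maps $\Psi$ commute with the maps $\A_m\to\T_m\subset\X_m\supset\B_m$. They preserve each $b_j$ and satisfy $\ell_\gamma\circ\Psi\le\ell_\gamma$ for all non-peripheral $\gamma$.
\end{theorem}

Both theorems are proved in \S\ref{sec:cells}. We recall coordinates in \S\ref{sec:coordinates} and attach a projection to each triangulation in \S\ref{sec:lambda}. Its effect on punctures and on closed curves is computed in \S\ref{sec:periphery} and \S\ref{sec:holonomy}. For $m=2$ the map $\Psi$ is the identity, so we assume $m\ge3$.


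\section{Coordinates}
\label{sec:coordinates}

A \emph{multi-index} is a finite formal sum $\beta=\sum\beta_p\,p$ of points of $\F$ with non-negative integer coefficients, and its degree is $\sum\beta_p$. Given a decorated positive map and $\beta$ of degree $m$, put
\[
A(\beta)=\Big|\bigwedge_p v_p^{\beta_p}\Big|,\qquad A(mp)=1.
\]
For $p,q,r,s$ in cyclic order, $\alpha$ of degree $m-2$ and $\sigma$ of degree $m-3$, put
\[
z_\alpha=\frac{A(\alpha+p+q)A(\alpha+r+s)}{A(\alpha+q+r)A(\alpha+s+p)},\qquad
\tau_\sigma=\frac{A(\sigma+2p+q)A(\sigma+2q+r)A(\sigma+2r+p)}{A(\sigma+2p+r)A(\sigma+2q+p)A(\sigma+2r+q)}.
\]
Fix $T$. The \emph{$\A$--coordinates} are the $A(\beta)$ whose support consists of two or three vertices of a triangle of $\widetilde T$. The \emph{$\X$--coordinates} are the $\tau_\sigma$ with $\sigma$ supported on a triangle $pqr$ of $\widetilde T$, together with the $z_\alpha$ with $\alpha$ supported on the common edge $pr$ of two triangles $pqr$ and $prs$. We use these facts from \cite[\S\S9--10]{FG}.

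\begin{enumerate}
\item[(F1)] The $\A$--coordinates may be arbitrary positive numbers, and they determine the decorated positive map up to $\PGL(m,\R)$. The same is true of the $\X$--coordinates and the undecorated map. A positive map has trivial stabiliser.
\item[(F2)] For $p,q,r,s$ in cyclic order and $\alpha$ of degree $m-2$ supported on them,
\begin{equation}\label{eq:oct}
A(\alpha+p+r)A(\alpha+q+s)=A(\alpha+p+q)A(\alpha+r+s)+A(\alpha+q+r)A(\alpha+s+p),
\end{equation}
and all six factors are positive.
\item[(F3)] On a finite polygon, the systems of $\A$--coordinates of the various triangulations are clusters of one skew-symmetric cluster algebra.
\item[(F4)] The holonomy depends smoothly on the $\X$--coordinates, and each $c_{j,i}$ is linear in their logarithms. If the axis of a non-peripheral element $\gamma$ crosses an edge of $\widetilde T$ ending at $p$, then $\rho(\gamma)$ is given by a totally positive matrix in a basis adapted to $\xi(p)$.
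\end{enumerate}

By (F1), a decoration of $(\rho,\xi)$ is $\gamma$--equivariant exactly when its $\A$--coordinates are $\gamma$--invariant. The logarithms of the $\pi_1(S)$--invariant coordinates identify each of $\A_m$ and $\X_m$ with $\R^{(m^2-1)(2g-2+n)}$. We call this the \emph{chart} of $T$. The words \emph{linear} and \emph{convex} always refer to logarithmic coordinates.

Lee and Schiffler~\cite{LS} proved that in a skew-symmetric cluster algebra, every cluster variable is a Laurent polynomial with non-negative coefficients in any cluster. The logarithm of a sum of exponentials of affine functions is convex. Applying (F3) to a finite polygon of $\widetilde T$ having $p$ and $q$ among its vertices therefore gives:
\begin{enumerate}
\item[(F5)] For all $p\neq q$, the function $\log A(ip+(m-i)q)$ is convex in the $\A$--coordinates of every $T$.
\end{enumerate}

We now describe the Fuchsian locus. In a suitable basis, a decorated positive map for $m=2$ consists of vectors $\pm k_p(1,t_p)$ with $k_p>0$. Its lambda lengths $\lambda_{pq}=k_pk_q|t_p-t_q|$ satisfy the Ptolemy relation. Let $f(t)=(1,t,\dots,t^{m-1})$ and decorate the osculating flag of $f$ at $t_p$ by
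\[
v_p^i=k_p^{\,i(m-i)}\,f(t_p)\wedge f'(t_p)\wedge\dots\wedge\frac{f^{(i-1)}(t_p)}{(i-1)!}.
\]
The confluent Vandermonde determinant gives
\begin{equation}\label{eq:fuchsian}
A(\beta)=\prod_{\{p,q\}}\lambda_{pq}^{\beta_p\beta_q}.
\end{equation}
We call these decorated maps \emph{Fuchsian}. They define equivariant embeddings $\A_2\subset\A_m$ and $\X_2\subset\X_m$ that are linear in every chart. By \eqref{eq:fuchsian} and (F1), the subspace $\X_2$ is cut out by the conditions that all $\tau_\sigma$ equal $1$ and that the $z_\alpha$ of each edge agree. On holonomy, the embedding is composition with the irreducible representation of $\PGL(2,\R)$. So on $\X_2$ the function $\ell_\gamma$ is hyperbolic length, and $c_{j,i}=b_j$.


\section{Lambda lengths}
\label{sec:lambda}

Define the \emph{lambda lengths} of any decorated positive map by
\[
\lambda_{pq}=\Big(\prod_{i=1}^{m-1}A\big(ip+(m-i)q\big)\Big)^{1/N}.
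\]
By \eqref{eq:fuchsian}, these are the classical lambda lengths in the Fuchsian case. By (F5), $\log\lambda_{pq}$ is convex for every $T$. Rescaling each $v^i_p$ by $t_{p,i}>0$ multiplies $\lambda_{pq}$ by $\kappa_p\kappa_q$, where $\kappa_p=(\prod_it_{p,i})^{1/N}$.

\begin{lemma}\label{lem:ptolemy}
If $p,q,r,s$ are in cyclic order, then
\[
\lambda_{pr}\lambda_{qs}\ge\lambda_{pq}\lambda_{rs}+\lambda_{qr}\lambda_{sp}.
\]
If equality holds, then the coordinates $z_\alpha$ of $pr$ agree and the coordinates $\tau_\sigma$ of $pqr$ equal $1$.
\end{lemma}

\begin{proof}
Exactly $N$ multi-indices $\alpha$ of degree $m-2$ are supported on the four points. Split the points into two pairs $\{a,b\}$ and $\{c,d\}$, and consider $\prod_\alpha A(\alpha+a+b)A(\alpha+c+d)$. The factor $A(\beta)$ occurs once for each of the two pairs that is contained in the support of $\beta$. It thus occurs twice if the support has four elements, and once if it has three. Hence the product equals $K(\lambda_{ab}\lambda_{cd})^N$, where $K$ does not depend on the splitting.

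Dividing \eqref{eq:oct} by its left side turns it into $1=\theta_\alpha+(1-\theta_\alpha)$, with $0<\theta_\alpha<1$. By the previous paragraph and the inequality of arithmetic and geometric means,
\[
\frac{\lambda_{pq}\lambda_{rs}+\lambda_{qr}\lambda_{sp}}{\lambda_{pr}\lambda_{qs}}
=\prod_\alpha\theta_\alpha^{1/N}+\prod_\alpha(1-\theta_\alpha)^{1/N}\le1,
\]
and equality forces all $\theta_\alpha$ to agree. The last claim follows from the identities
\[
z_\alpha=\frac{\theta_\alpha}{1-\theta_\alpha},\qquad
\tau_\sigma=\frac{\theta_{\sigma+p}\,(1-\theta_{\sigma+q})}{\theta_{\sigma+q}\,(1-\theta_{\sigma+r})},
\]
which one obtains by writing each $\theta$ and $1-\theta$ as a quotient of terms of \eqref{eq:oct} and cancelling.
\end{proof}

Given a decorated positive map $x$, let $\pi_T(x)$ be the Fuchsian one that has the same lambda lengths on the edges of $\widetilde T$. By \eqref{eq:fuchsian}, $\pi_T$ is a linear projection in the $\A$--coordinates of $T$, and it commutes with $\pi_1(S)$. It takes changes of decoration to changes of decoration, and these form the kernel of the linear map to $\X$--coordinates. We therefore obtain projections
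\[
\pi_T\colon\A_m\to\A_2\qquad\text{and}\qquad\pi_T\colon\X_m\to\X_2,
\]
which are linear in the chart of $T$ and commute with forgetting the decoration.

Call an edge of $\widetilde T$ \emph{strict} if the inequality of Lemma~\ref{lem:ptolemy} is strict for the quadrilateral around it. This does not depend on the decoration. So for $x\in\X_m$ the set of strict edges is $\pi_1(S)$--invariant. By the lemma, it is non-empty unless $x\in\X_2$.

Put $\delta_{uw}=\lambda_{uw}(x)/\lambda_{uw}(\pi_Tx)$, so that $\delta=1$ on the edges of $\widetilde T$. Suppose that $uw$ crosses the edge $ab$ of $\widetilde T$. Comparing Lemma~\ref{lem:ptolemy} for $x$ with the Ptolemy relation for $\pi_Tx$ gives
\begin{equation}\label{eq:delta}
\delta_{uw}\ge\theta\,\delta_{ua}\delta_{bw}+(1-\theta)\,\delta_{ub}\delta_{aw}\qquad\text{for some }0<\theta<1.
\end{equation}

\begin{lemma}\label{lem:arcs}
Every chord satisfies $\delta_{uw}\ge1$. If $uw$ crosses a strict edge, then $\delta_{uw}>1$.
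\end{lemma}

\begin{proof}
We induct on the number of edges of $\widetilde T$ crossed by $uw$. If there are none, then $uw$ is an edge. Otherwise let $ab$ be one of them. An edge crossing a side of the quadrilateral $uawb$ cannot cross $ab$, so it crosses $uw$. Each side therefore crosses fewer edges than $uw$ does, and \eqref{eq:delta} gives $\delta_{uw}\ge1$.

Now suppose that $uw$ crosses a strict edge $e$. If it crosses no other edge, then $\delta_{uw}>1$ by the definition of strictness. Otherwise choose $ab\neq e$. Then $e$ crosses a side of $uawb$. That side has $\delta>1$ by induction, and \eqref{eq:delta} applies again.
\end{proof}


\section{Periphery}
\label{sec:periphery}

Let $h_p(q,r)=\lambda_{qr}/(\lambda_{pq}\lambda_{pr})$. In the Fuchsian case this is the length of the horocyclic arc in the corner $p$ of the triangle $pqr$. In general it depends on the decoration only at $p$, where it scales by $\kappa_p^{-2}$.

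\begin{lemma}\label{lem:boundary}
On $\X_m$ we have $b_j\circ\pi_T=b_j$, and hence $c_{j,i}\circ\pi_T=b_j$.
\end{lemma}

\begin{proof}
Let $\gamma$ and $p$ be as in the definition of $b_j$, let $pqr$ be a triangle of $\widetilde T$, and choose any decoration. Applying $\rho(\gamma)$ to the three decorated flags preserves their lambda lengths and rescales $v^i_p$ by $\mu_1\cdots\mu_i$. Hence $e^{b_j}=h_p(\gamma q,\gamma r)/h_p(q,r)$. The right side involves only edges of $\widetilde T$, so $\pi_T$ does not change it.
\end{proof}

We need a second version of horocyclic length, which is additive. For $\alpha$ of degree $m-2$, put
\[
R_\alpha(q,r)=\frac{A(\alpha+2p)A(\alpha+q+r)}{A(\alpha+p+q)A(\alpha+p+r)},\qquad
H_p(q,r)=\frac1N\sum_\alpha(\alpha_p+1)R_\alpha(q,r),
\]
where the sum runs over the $\alpha$ supported on $p,q,r$. The weights $\alpha_p+1$ add up to $N$. On $\A_m$, let $H_j$ be the sum of these quantities over the corners of $T$ at the $j$-th puncture, and let $H=\sum_jH_j$.

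\begin{lemma}\label{lem:horocycle}
The function $H$ does not depend on $T$ and is convex in every chart. For every $T$ and every $x\in\A_m\setminus\A_2$ we have $H(\pi_Tx)<H(x)$.
\end{lemma}

\begin{proof}
Independence of $T$ is known from \cite{GS}, and here is a direct argument. Let $p,q,r,s$ be in cyclic order. The relations \eqref{eq:oct} at $\alpha$ and at $\sigma+p$ can be rewritten as
\[
R_\alpha(q,s)=R_\alpha(q,r)+R_\alpha(r,s),\qquad
R_{\sigma+r}(q,s)=R_{\sigma+s}(q,r)+R_{\sigma+q}(r,s).
\]
Sum the first with weights $\alpha_p+1$ and the second with weights $\sigma_p+1$, over all multi-indices supported on the four points, and subtract. What remains is $H_p(q,s)=H_p(q,r)+H_p(r,s)$. So flips do not change $H_j$. It follows that $H$ is a positive combination of monomials in the coordinates of every $T$, and hence is convex.

Next consider $\prod_\alpha R_\alpha(q,r)^{\alpha_p+1}$, taken over the $\alpha$ supported on $p,q,r$. The exponent of $A(\beta)$ in this product is
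\begin{itemize}
\item $(\beta_p-1)+(\beta_p+1)-2\beta_p=0$ if the support of $\beta$ is $\{p,q,r\}$;
\item $(\beta_p-1)-\beta_p=-1$ if the support is $\{p,q\}$ or $\{p,r\}$;
\item $1$ if the support is $\{q,r\}$.
\end{itemize}
The product is therefore $h_p(q,r)^N$. The inequality of means gives $H_p(q,r)\ge h_p(q,r)$, with equality exactly when every $R_\alpha(q,r)$ equals $h_p(q,r)$. By \eqref{eq:fuchsian}, equality holds for Fuchsian maps. Since $x$ and $\pi_Tx$ have the same $h$ at every corner of $T$, we get $H(\pi_Tx)\le H(x)$.

Suppose equality holds. Then $x$ and $\pi_Tx$ have the same $R_\alpha$ at every corner. View the multi-indices of degree $m$ on a triangle as a triangular grid. The equality of the $R_\alpha$ says that $\log A(x)-\log A(\pi_Tx)$ is affine on each rhombus formed by two adjacent triangles of the grid. So it is affine on the whole grid. It vanishes at the three corners, and hence $x=\pi_Tx\in\A_2$.
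\end{proof}


\section{Holonomy}
\label{sec:holonomy}

Outside $\T_m$ there are no $\rho$--equivariant decorations, and closed curves take the place of arcs and horocycles.

\begin{lemma}\label{lem:length}
For non-peripheral $\gamma\ne1$, the function $\ell_\gamma$ on $\X_m$ is smooth and is convex in every chart. It satisfies $\ell_\gamma(\pi_Tx)\le\ell_\gamma(x)$, and the inequality is strict if the axis of $\gamma$ crosses a strict edge of $\widetilde T$.
\end{lemma}

\begin{proof}
Totally positive matrices have distinct positive eigenvalues, so smoothness follows from (F4). Let $e$ be an edge of $\widetilde T$ crossed by the axis, and let $p$ be an endpoint of $e$. Since $\langle\gamma\rangle$ acts freely on $\F$, every $x\in\X_m$ has a $\gamma$--equivariant decoration. Let $G$ be the totally positive matrix in (F4). Up to a factor independent of $k$, the number $A(ip+(m-i)\gamma^kp)$ is a fixed entry of $(\bigwedge^{m-i}G)^k$. By Perron's theorem its exponential growth rate is $\mu_1\cdots\mu_{m-i}$. Hence
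\begin{equation}\label{eq:limit}
\ell_\gamma=\lim_{k\to\infty}\frac2k\log\lambda_{p,\gamma^kp}.
\end{equation}

Choose $\gamma$--equivariant decorations of two points of $\X_m$ and interpolate their $\A$--coordinates linearly. This gives $\gamma$--equivariant decorations along the segment joining the two points in the chart of $T$. By (F5) and \eqref{eq:limit}, $\ell_\gamma$ is a limit of convex functions on this segment, so it is convex.

The induced decoration of $\pi_Tx$ is again $\gamma$--equivariant. So Lemma~\ref{lem:arcs} and \eqref{eq:limit} give $\ell_\gamma(\pi_Tx)\le\ell_\gamma(x)$.

Finally, suppose that $e$ is strict. The edges $\gamma^ke$ cross the axis in order, and no two share an endpoint. Let $\eta_k$ be the least value of $\delta$ on the four chords joining an endpoint of $e$ to an endpoint of $\gamma^{2k}e$. For $k=1$ these chords cross the strict edge $\gamma e$, so $\eta_1>1$. Using \eqref{eq:delta} with $ab=\gamma^{2k}e$ and the $\gamma$--invariance of $\delta$, we get $\eta_{k+1}\ge\eta_k\eta_1$. Thus $\delta_{p,\gamma^{2k}p}\ge\eta_1^k$, and \eqref{eq:limit} yields $\ell_\gamma(x)-\ell_\gamma(\pi_Tx)\ge\log\eta_1>0$.
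\end{proof}


\section{Cells}
\label{sec:cells}

For $x\in\X_m$, define
\[
L_T(x)=\sum_{e\in T}\Big(\log\frac{\lambda_{pq}\lambda_{rs}}{\lambda_{qr}\lambda_{sp}}\Big)^2,
\]
where $pqrs$ is the quadrilateral around a lift $pr$ of $e$. This is the sum of the squares of the shear coordinates of $\pi_Tx$. We need two more lemmas, whose proofs are deferred until after those of the theorems.

\begin{lemma}\label{lem:height}
On each of $\A_m$ and $\X_m$ there is a smooth proper function $F\ge0$ that is convex in every chart and satisfies $F(\pi_Tx)<F(x)$ for all $T$ and all $x\notin Y$.
\end{lemma}

\begin{lemma}\label{lem:finite}
For each compact $K\subset\X_m$ and each $C>0$, only finitely many $T$ satisfy $\min_KL_T\le C$.
\end{lemma}

Let $\chi(t)=te^{-1/t}$ for $t>0$ and $\chi(t)=0$ for $t\le0$. By Lemma~\ref{lem:finite}, the sum $\sum_T\chi(r-L_T(x))^2$ is locally finite in $(r,x)$. As a function of $r$ it increases from $0$ to $\infty$, with positive derivative wherever it is non-zero. So it equals $1$ at a unique value $r(x)$, which is smooth in $x$. The functions $\psi_T=\chi(r-L_T)$ form a smooth, locally finite, equivariant family with $\sum\psi_T^2=1$. We pull them back to $\A_m$.

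On $\A_m$ and on $\X_m$, let $Z_T$ be the vector field given in the chart of $T$ by $Z_T(x)=\pi_T(x)-x$. The invariant vector field announced in \S\ref{sec:positive} is
\[
Z=\sum_T\psi_T^2\,Z_T.
\]
If a smooth function $f$ is convex in every chart, then
\begin{equation}\label{eq:descent}
Zf\le\sum_T\psi_T^2\,(f\circ\pi_T-f),
\end{equation}
with equality if $f$ is linear in every chart.

A complete vector field $U$ is \emph{Euler-like} along a submanifold $Y\subset M$ if it vanishes on $Y$ and $Uf-f$ vanishes to second order along $Y$ for every smooth $f$ that vanishes on $Y$. By \cite[\S2.3]{BLM}, there is then a unique tubular neighbourhood embedding of the normal bundle $\nu$ of $Y$ into $M$ that carries the Euler vector field to $U$. Here a tubular neighbourhood embedding is required to induce the identity on $Y$ and on $\nu$. The embedding commutes with every diffeomorphism preserving $Y$ and $U$.

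\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
First let $M$ be $\A_m$ or $\X_m$. By \eqref{eq:descent} and Lemma~\ref{lem:height}, $ZF<0$ off $Y$, while $Z$ vanishes on $Y$. Since $F$ is proper, each forward trajectory of $Z$ stays in a compact set. Its set of accumulation points is non-empty and preserved by the flow, and $F$ is constant on it. So this set lies in $Y$.

Lemma~\ref{lem:boundary} and \eqref{eq:descent} give
\[
Zb_j=0,\qquad Zc_{j,i}=b_j-c_{j,i}.
\]
Since $b_j$ is an average of the $c_{j,i}$, the field $Z$ is tangent to $\T_m$, and its forward flow preserves $\B_m$. An accumulation point has the same $b_j$ as the trajectory. So for all four choices of $M$, every forward trajectory stays in $M$ and accumulates at a point of $Y$.

Let $g_T$ be the Euclidean metric of the chart of $T$, and give $M$ the invariant Riemannian metric
\begin{equation}\label{eq:metric}
\sum_T\big(\psi_T^2\,g_T+(d\psi_T)^2\big),
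\end{equation}
adding $\sum_{j,i}(d\log c_{j,i})^2$ if $M=\B_m$. This metric is complete. Indeed, along a half-open path of finite length, $(\psi_T)_T$ converges in the unit sphere of $\ell^2$. So some $\psi_T$ is eventually bounded away from $0$. The tail of the path then has finite $g_T$--length and converges in the chart of $T$. In the case of $\B_m$, the extra term keeps the limit inside $\B_m$.

The invariant vector field $U=-Z/(1+|Z|^2)$ is bounded, hence complete. If $f$ vanishes on $Y$, then $f\circ\pi_T=0$, so Taylor's formula shows that $f+Z_Tf$ vanishes to second order along $Y$. The same is then true of $f+Zf$ and of $f-Uf$. Thus $U$ is Euler-like, and we obtain an equivariant embedding $\Theta\colon\nu\to M$. Its image is an open neighbourhood of $Y$ and a union of orbits of $U$. These are also the orbits of $Z$, and every orbit meets every neighbourhood of $Y$. Hence $\Theta$ is onto.

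It follows that each forward trajectory of $Z$ converges, and that the limit map $\Psi$ corresponds to the projection of $\nu$. The natural maps between the four spaces carry $Z$ to $Z$, so they commute with $\Psi$. Finally, $Zb_j=0$, and $Z\ell_\gamma\le0$ by \eqref{eq:descent} and Lemma~\ref{lem:length}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:bundle} and \eqref{eq:classical}, $\Pi\circ\Psi\colon M\to\W$ is the projection of an equivariant vector bundle of rank $\dim M-\dim Y=d$. The set $\C(\Delta)$ is the preimage of the convex set $\W(\Delta)$, over which the bundle is trivial. This gives the product structure, and shows that $\mathring{\C}(\Delta)$ is an open cell of dimension $|\Delta|+d$ that is dense in the closed set $\C(\Delta)$. The cells partition $M$ and are permuted in the same way as the $\Delta$.

If $n=1$, then changing the decoration of a point of $\A_2$ only rescales its weights, so $\Pi$ induces $\T_2\cong\W/\R_+$. As $\Psi$ commutes with forgetting the decoration, $\Delta_x$ depends only on the image of $x$ in $\T_m$. The argument above now applies to the bundle $\T_m\to\W/\R_+$.
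\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:height}]
Fix an ideal triangulation $T_*$. We first find a function that has all the required properties, except that it is only known to be proper on $Y$.

On $\A_m$, take $F=H+\sum_{e\in T_*}\lambda_e$. Convexity and the strict inequality follow from (F5) and Lemmas~\ref{lem:arcs} and~\ref{lem:horocycle}. On $\A_2$ the identity $h_p(q,r)h_q(r,p)=\lambda_{pq}^{-2}$ gives $1/F\le\lambda_e\le F$ for $e\in T_*$, so $F$ is proper there.

On $\X_m$, take $F=\sum\ell_\gamma$ over the following finite set of non-peripheral elements. One of them represents a filling curve. It crosses every edge of every $T$, so Lemma~\ref{lem:length} gives convexity and the strict inequality. In addition, for each edge of $T_*$ and the quadrilateral $pqrs$ around one of its lifts, include an element whose axis crosses $pq$ and $rs$, and one whose axis crosses $qr$ and $sp$. These exist because axes are dense among geodesics.

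At a point of $\X_2$, let $D$ and $D'$ be the hyperbolic distances between these two pairs of opposite sides. The geodesic axes cross the same edges as before, and each meets a triangle in a segment no longer than its translation length. So $D,D'\le2F$. The cross-ratio of the edge equals $\sinh^{-2}(D/2)=\sinh^2(D'/2)$, and is therefore bounded above and below in terms of $F$. Hence $F$ is proper on $\X_2$.

In either case, let $K$ be a non-empty sublevel set of $F$ in the whole space. It is closed and convex in the chart of $T_*$, and $\pi_{T_*}$ maps it into the compact set $K\cap Y$. If $K$ were unbounded, it would contain a ray $y+tv$, $t\ge0$, with $y\in K\cap Y$ and $v\neq0$. The projection of the ray is bounded, so $\pi_{T_*}v=0$. Then $y+v\notin Y$ and $F(y+v)>F(y)$. By convexity $F$ is unbounded on the ray, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:finite}]
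Let $T_1,\dots,T_k$ represent the orbits of ideal triangulations. The subsets $K_1=\{F\le\max_KF\}$ and $K_2=\bigcup_i\{L_{T_i}\le C\}$ of $\X_2$ are compact. Suppose that $T=\phi T_i$ for a mapping class $\phi$, and that $L_T(x)\le C$ for some $x\in K$. Then $\pi_Tx\in K_1\cap\phi K_2$. Proper discontinuity on $\X_2$ leaves finitely many possibilities for $\phi$.
\end{proof}

The field $Z$ does not involve $F$ or $T_*$. Replacing $\chi$ by another function with the same properties replaces $\Theta$ by some $\Theta'$, and the equivariant diffeomorphism $\Theta'\Theta^{-1}$ takes the old cells to the new ones.

The bundle over $\T_2$ has a familiar description, which for $m=3$ is the one in \cite{BH}.

\begin{corollary}\label{cor:complex}
The space $\T_m$ is equivariantly diffeomorphic to $Q^3\oplus\dots\oplus Q^m$, where $Q^k\to\T_2$ is the bundle of holomorphic $k$--differentials with poles of order at most $k-1$ at the punctures. In particular, $\T_m$ has an invariant complex structure.
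\end{corollary}

\begin{proof}
A regular unipotent matrix fixes a unique flag, which depends smoothly on the matrix, and positivity is an open condition. So near $\T_2$, holonomy identifies $\T_m$ with an open set in the manifold of conjugacy classes of representations with regular unipotent peripheral holonomy. Its tangent space is the parabolic cohomology $H^1_{\mathrm{par}}(\pi_1(S),\mathfrak{sl}_m)$. At a Fuchsian point, $\mathfrak{sl}_m=\bigoplus_{k=2}^m\mathrm{Sym}^{2k-2}\R^2$, and the summand $k=2$ gives the tangent space of $\T_2$. The Eichler--Shimura isomorphism \cite[Ch.~8]{Shimura} identifies the parabolic cohomology of the $k$-th summand with the fibre of $Q^k$, as real vector spaces. It is given by period integrals, so it is equivariant and varies smoothly. Now apply Theorem~\ref{thm:bundle}.
\end{proof}


\section{Strictly convex projective structures}
\label{sec:projective}

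Let $m=3$. Then $\T_3$ is the moduli space of marked strictly convex projective structures of finite volume, and a point of $\A_3$ adds a light-cone vector $v^1$ and a covector $v^2$ at each cusp \cite{HLTT}. Forgetting the covectors gives the decorated space $\widetilde\T_+$ of \cite{HT}. The faces of the convex hull of the vectors $v^1_p$ project to the \emph{Cooper--Long decomposition} of $S$ \cite{CL}.

Fix $T$. We use the coordinates $u_t=1/A(p+q+r)$ for each triangle $t=pqr$, and $a_h=A(2p+q)$ for each oriented edge $h=pq$. Rescaling a covector multiplies the $a_h$ of all edges leaving that puncture by a common factor. For the edge $e=pr$ of the quadrilateral $pqrs$, put
\begin{align*}
O_e&=\frac{A(p+q+s)+A(q+r+s)-A(p+q+r)-A(p+r+s)}{A(p+q+r)A(p+r+s)}\\
&=u_{pqr}\Big(\frac{a_{pq}}{a_{pr}}+\frac{a_{rq}}{a_{rp}}-1\Big)+u_{prs}\Big(\frac{a_{ps}}{a_{pr}}+\frac{a_{rs}}{a_{rp}}-1\Big),
\end{align*}
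where the second line uses \eqref{eq:oct}. This is a function on $\widetilde\T_+$, and it is a positive multiple of the outitude of \cite{HLTT}. By \cite{TW,HLTT}, $T$ contains the Cooper--Long decomposition if and only if $O_e\ge0$ for all $e\in T$, and that decomposition then consists of the edges with $O_e>0$.

The linear forms that equal $1$ on the vectors of $pqr$ and of $prs$ differ by $\pm O_e\det(v^1_p,v^1_r,\cdot\,)$. So the weights $O_e$ are the same for every $T$ containing the Cooper--Long decomposition. They define an equivariant map
\[
O\colon\widetilde\T_+\to\W.
\]
Let $V=\sum_t1/u_t$. A flip at $e$ changes $V$ by a positive multiple of $O_e$. In particular, $V$ is also the same for all these $T$.

The map $O$ is continuous. Indeed, let $x$ have Cooper--Long decomposition $\Delta$, and for $x'$ near $x$ choose $T\supseteq\Delta$ minimising $V(x')$. Then $O_e(x')\ge0$ on $T\setminus\Delta$ by minimality, and on $\Delta$ by continuity. So a neighbourhood of $x$ is covered by finitely many closed sets on which $O$ is continuous.

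\begin{theorem}\label{thm:CL}
The space $\widetilde\T_+$ is equivariantly homeomorphic to a vector bundle over $\W$ with projection $O$. Moreover, there is an equivariant homeomorphism of $\A_3$ that takes each cell $\mathring{\C}(\Delta)$ onto the set of points whose Cooper--Long decomposition is $\Delta$.
\end{theorem}

If $n=1$, then rescaling the vector $v^1$ rescales $O$, so $\T_3$ is the part of this bundle over the weightings of total weight $1$. For the once-punctured torus this gives Theorem~1 of \cite{HT}.

\begin{lemma}\label{lem:fibre}
Let $\omega\in\W(T)$. The fibre $O^{-1}(\omega)$ is non-empty, and $(O_e)_{e\in T}$ is a submersion along it. The restriction of $V$ to the fibre is proper and has exactly one critical point, which is a non-degenerate minimum.
\end{lemma}

\begin{proof}
Let $w\in\R^T$, and write $w_h$ for the value of $w$ on the edge underlying $h$. Then
\begin{equation}\label{eq:Q}
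\sum_ew_eO_e=\sum_tu_tP_t,\qquad
P_t=\sum_{(h,k)}\Big(w_h\frac{a_k}{a_h}+w_k\frac{a_h}{a_k}\Big)-\sum_{e}w_e,
\end{equation}
where in $P_t$ the sums run over the three corners and the three sides of $t$, and $h,k$ are the oriented edges leaving a corner. The derivative of $\sum w_eO_e$ with respect to $\log a_h$ is the sum of $u_ta_ha_k(w_k/a_k^2-w_h/a_h^2)$ over the corners on either side of $h$. The maximum principle around each puncture and the connectedness of $T$ give:
\begin{enumerate}
\item[($*$)] If all these derivatives vanish, then $w_h/a_h^2$ is constant around each puncture. In particular, the $w_e$ are all positive, all zero or all negative.
\end{enumerate}

\emph{Properness.} Take all $w_e=1$. Then $P_t\ge3$, and $P_t$ exceeds each ratio occurring in it. Upper bounds on $V$ and on $\sum O_e$ therefore bound all $u_t^{\pm1}$ and all these ratios. So they define a compact subset of $\widetilde\T_+$.

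\emph{Non-emptiness.} Consider the set where $O_e\le\omega_e$ for all $e\in T$. It is non-empty: the Fuchsian point $\Pi^{-1}(\omega)$ has $O_e=0$ whenever $\omega_e=0$, and we may multiply all its $u_t$ by a small constant. By the previous paragraph, $V$ attains a minimum on this set. At the minimum there is a non-trivial relation $c\,dV+\sum w_e\,dO_e=0$ in which $w_e=0$ whenever $O_e<\omega_e$. As $dV\ne0$, we have $w\ne0$. As $V$ does not involve the $a_h$, statement ($*$) shows that no $w_e$ vanishes. So the minimum lies in $O^{-1}(\omega)$.

\emph{Submersion.} Suppose $\sum w_e\,dO_e=0$ at a point of the fibre. Scaling all $u_t$ gives $\sum w_e\omega_e=0$, so $w=0$ by ($*$).

\emph{Critical points.} Let $(\bar u,\bar a)$ be a critical point of $V$ on the fibre. It is then a critical point of $G=V+\sum w_eO_e$ on $\widetilde\T_+$ for some $w$. Scaling all $u_t$ gives $\sum w_e\omega_e=V>0$, so all $w_e$ are positive by ($*$). Differentiating in $u_t$ gives $P_t(\bar a)=\bar u_t^{-2}$. Put $\zeta_h=\log(a_h/\bar a_h)$. Then \eqref{eq:Q} and ($*$) yield
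\[
G(u,a)-G(\bar u,\bar a)=\sum_t\Big(\frac{(u_t-\bar u_t)^2}{u_t\bar u_t^2}+2u_t\sum_{(h,k)}\sqrt{w_hw_k}\,\big(\cosh(\zeta_h-\zeta_k)-1\big)\Big).
\]
So the point is the unique global minimum of $G$ on $\widetilde\T_+$, and it is non-degenerate. Since $G-V$ is constant on the fibre, the same holds for $V$ there. A critical point exists by properness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CL}]
Let $K_j$ be the sum of $A(p+q+r)/(a_{pq}a_{pr})$ over the corners at the $j$-th puncture. It does not depend on $T$, by the first identity in the proof of Lemma~\ref{lem:horocycle} with $\alpha=p$. It has degree $-2$ in the $j$-th covector and does not involve the others. The functions $\log K_j$ therefore give an equivariant splitting $\A_3=\widetilde\T_+\times\R^n$. Restricting \eqref{eq:metric} to $\widetilde\T_+\times\{0\}$ gives a complete invariant metric.

On each fibre of $O$, let $\nabla V$ and $\nabla^2V$ be the gradient and the Hessian endomorphism of $V$ for the induced metric, and put
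\[
U=\big((\nabla^2V)^2+|\nabla V|^2\,\mathrm{Id}\big)^{-1/2}\,\nabla V.
\]
By Lemma~\ref{lem:fibre} the endomorphism in brackets is positive definite, so $U$ is smooth. It has norm at most $1$, so it is complete. Its linear part at the minimum $x_\omega$ is the identity, and $UV>0$ elsewhere. Since $V$ is proper, every backward trajectory converges to $x_\omega$. The result quoted from \cite{BLM} now gives a canonical diffeomorphism from the tangent space $E_\omega$ of the fibre at $x_\omega$ onto the fibre.

These maps vary smoothly over each $\W(T)$. To see this, use the implicit function theorem to extend $\omega\mapsto x_\omega$ locally to a smooth section of critical points of $V$ on the fibres of the submersion $(O_e)_{e\in T}$. The formula for $U$ makes sense near this section, and after a cut-off it is Euler-like along it. Its tubular neighbourhood embedding is smooth, and by uniqueness it agrees with the fibrewise maps near the section. The flow of $U$ spreads smoothness to the whole fibres, for the maps and for their inverses. As $\W$ is locally finite and $O$ is continuous, the $E_\omega$ form a vector bundle $E$, and we obtain an equivariant homeomorphism $E\to\widetilde\T_+$ over $\W$ whose fibre derivative is continuous. This proves the first claim. It also identifies $O\colon\A_3\to\W$ with the bundle $E'=E\oplus\R^n$.

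It remains to compare $E'$ with the normal bundle $\nu$ of $\A_2$ in $\A_3$. On $\A_2$ we have $a_{pq}=\lambda_{pq}^2$ and $1/u_{pqr}=\lambda_{pq}\lambda_{qr}\lambda_{rp}$, and $H$ is the sum of the $h_p(q,r)$ over all corners. It follows that $\lambda_e^2O_e=-\partial H/\partial\log\lambda_e$, and so
\[
\Big(\lambda_e^2\,\frac{\partial O_e}{\partial\log\lambda_{e'}}\Big)_{e,e'\in T}=-\mathrm{Hess}\,H-\mathrm{diag}\big(2\lambda_e^2O_e\big).
\]
The Hessian of $H$ on $\A_2$ is positive definite, because the linear functions $\log h_p(q,r)$ determine the $\log\lambda_e$. So this matrix is invertible where all $O_e\ge0$. The tangent spaces of the fibres of $O$ are therefore complementary to $\A_2$, which gives an equivariant isomorphism $\nu\cong(O|_{\A_2})^*E'$.

For $y\in\A_2$, the weightings $O(y)$ and $\Pi(y)$ have the same support. Linear interpolation of weights is thus an equivariant homotopy from $O|_{\A_2}$ to $\Pi$. For proper actions, equivariantly homotopic maps have isomorphic pull-backs \cite[\S1]{LO}, so $\nu\cong\Pi^*E'$. Together with Theorem~\ref{thm:bundle}, this gives an equivariant homeomorphism
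\[
\Phi\colon\A_3\cong\nu\cong\Pi^*E'\cong E'\cong\A_3
\]
with $O\circ\Phi=\Pi\circ\Psi$. Taking supports proves the second claim.
\end{proof}


\section{Conclusion}

The combinatorial model of Teichm\"uller space persists for every $m$: the cells are indexed in the same way and only acquire a Euclidean factor. Cusps and geodesic boundary are handled by a single smooth map $\Psi$ on $\X_m$. It preserves boundary lengths, so it is compatible with opening a cusp into a boundary component.

Several questions remain. The problem in \cite{HLTT} is posed for arbitrary semisimple groups, and we have treated only $\PGL(m,\R)$. For other split groups, the main missing ingredients are analogues of Lemmas~\ref{lem:ptolemy} and~\ref{lem:horocycle}. Our cells are defined by a flow, and we do not know whether they can be made semi-algebraic when $m\ge4$, as Theorem~\ref{thm:CL} shows they can when $m=3$. Finally, it is natural to ask whether Theorem~\ref{thm:bundle} and Corollary~\ref{cor:complex} hold for closed surfaces, with finite maximal laminations in place of ideal triangulations.


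\end{document}
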